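\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[prop]{Remarks}
\newcommand{\su}{\mathcal{SU}_C(2)}
\newcommand{\oo}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\ct}{\widetilde C}
\newcommand{\zt}{\tilde z}
\newcommand{\wt}{\tilde w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Heisenberg invariant quartics and the equations of $\su$ in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $C$ be a smooth complex projective curve of genus $g$ without vanishing theta-nulls. Let $M=\su$ be the moduli variety of semistable rank 2 bundles on $C$ with trivial determinant, mapped in the usual way to $|2\Theta|=\bP^{2^g-1}$. For $g=3$ the image is Coble's quartic \cite{C}, \cite{NR}. For $g=4$, Oxbury and Pauly \cite{OP} showed that exactly one Heisenberg-invariant quartic is singular along $M$, and they conjectured that it has no other singularities. In higher genus $M$ is known to be quadratically and quartically normal \cite{B}, \cite{vGP}. For a generic curve, Abe \cite{A} proved projective normality, and a theorem of Manon \cite{Ma} implies that the ideal is generated in degrees at most 4.

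Our aim is to extend both the theorem and the conjecture of \cite{OP} beyond genus 4, and to write the quartics down. We need one condition on the canonical curve. Given $w\in C$, consider the points $z\ne w$ for which there is a canonical divisor
\[
2D+z+w,\qquad D\ge 0 .
\]
There are at most $n_g=2^{2g-3}(g-2)+2^{g-2}$ such points $z$. We call $w$ \emph{separating} if there are exactly $n_g$. A general point of a general curve is separating (proposition \ref{general}). Put
\begin{gather*}
r_g=\Bigl(\frac{5+\sqrt5}2\Bigr)^{g-1}+\Bigl(\frac{5-\sqrt5}2\Bigr)^{g-1},\\
d_g=\frac{(2^g+1)(2^{g-1}+1)}3-r_g,\qquad e_g=r_g-\frac{3^g+1}2 .
\end{gather*}

\begin{theo}\label{main}
Let $C$ be a curve of genus $g\ge4$ without vanishing theta-nulls. If $g\geq 6$, suppose that $C$ has a separating point.
\begin{enumerate}
\item The Heisenberg-invariant quartics singular along $\su$ form a vector space of dimension $d_g$, and $\su$ is their common singular scheme.
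\item Their partial derivatives generate the homogeneous ideal of $\su$ in every degree except $4$. The ideal is minimally generated by $2^gd_g$ cubics and $e_g$ invariant quartics.
\end{enumerate}
\end{theo}

The first values are as follows.
\[
\begin{array}{c|cccc}
g&4&5&6&7\\ \hline
d_g&1&12&90&545\\
e_g&9&53&260&1156\\
n_g&68&392&2064&10272
\end{array}
\]
So for \emph{every} curve of genus 5 without vanishing theta-nulls, $M\subset\bP^{31}$ is the common singular scheme of twelve quartics. The case $g=4$ contains the theorem and the conjecture quoted above. For $g\geq5$ no single quartic has singular scheme $M$ (remarks \ref{sharp}).

The quartics have a closed formula. For a characteristic $m=(\varepsilon,\varepsilon')\in\mathbf F_2^{2g}$, let $\theta_m$ be the corresponding theta function, and let $q_m=\sum_\sigma(-1)^{\sigma\cdot\varepsilon'}X_\sigma X_{\sigma+\varepsilon}$ in the standard coordinates of $|2\Theta|$. Define
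\begin{equation}\label{Qx}
Q_x=2^{-g}\sum_{m\ \mathrm{even}}\frac{\theta_m(2x)}{\theta_m(0)}\,q_m^2 .
\end{equation}
Up to a scalar this depends only on the image of $x\in\bC^g$ in the Jacobian. Let $\kappa$ be Riemann's theta characteristic.

\begin{theo}\label{explicit}
Let $C$ have genus $g\geq4$ and no vanishing theta-nulls. For every canonical divisor $2D+z+w$ with $D\geq0$ and $z\neq w$, the quartic $Q_{D+z-\kappa}$ is singular along $\su$. If $w$ is separating, the partial derivatives of the resulting $n_g$ quartics generate the ideal of $\su$ in all degrees $\ge5$.
\end{theo}

We have not been able to remove the hypothesis on separating points when $g\ge6$, and we know no curve for which the conclusion of theorem \ref{main} requires it.

In section \ref{hitchin} we use Hitchin's connection and Manon's theorem to reduce the problem to degrees 4 and 5. Sections \ref{divisors} and \ref{hecke} produce the quartics. In sections \ref{three} and \ref{prym} we find all quartics containing $M$. As in \cite{vGP} and \cite{OP}, we restrict to the eigenspaces spanned by Prym varieties. The main step is in section \ref{quintics}: if $Q'$ is one of the additional quartic generators and $X$ is a linear form, then $(2^g-8)XQ'$ lies in the ideal generated by the cubics. Section \ref{five} deals with the special curves of genus 5.

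\section{Preliminaries}\label{prelim}

Write $N=2^g$. Let $J$ be the Jacobian, with theta function $\theta=\theta_0$ and divisor $\Theta=\{a\mid h^0(\kappa a)>0\}$. We use both additive and tensor notation in $J$. Give $U=H^0(J,2\Theta)$ the bilinear form for which the standard second order theta functions are orthonormal. With $k(a)=\theta(\cdot+a)\theta(\cdot-a)\in U$ we have $f(a)=\la f,k(a)\ra$.

The Heisenberg group acts on $U$ through the orthogonal matrices $H_m$, where $(H_mf)_\sigma=(-1)^{\sigma\cdot\varepsilon'}f_{\sigma+\varepsilon}$. The matrix $H_m$ is symmetric for even $m$ and skew for odd $m$. We have $H_nH_m=\pm H_{m+n}$ and $H_nH_mH_n^t=(-1)^{\la m,n\ra}H_m$. We identify $u\otimes v$ with the matrix $uv^t$. Orthogonality of the $H_m$ and the addition formula give
\begin{equation}\label{addition}
u\otimes v=\frac1N\sum_m\la u,H_mv\ra H_m,\qquad
\la k(a),H_mk(b)\ra=\theta_m(a+b)\theta_m(a-b).
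\end{equation}
Since no even theta constant vanishes, multiplication $\mathrm{Sym}^2U\to H^0(4\Theta)$ is injective. By (\ref{addition}), the function $a\mapsto f(a+x)f(a-x)$ is the image of the symmetric matrix
\[
A(x)=\frac1N\sum_{m\ \mathrm{even}}\frac{\theta_m(2x)}{\theta_m(0)}\,q_m(f)\,H_m .
\]
We regard the entries of $A(x)$ as quadratic forms in the variable $f\in U$. Then
\begin{equation}\label{Aprops}
\begin{gathered}
Q_x=\la A(x)f,f\ra,\qquad \nabla Q_x=4A(x)f,\qquad A(0)=f\otimes f,\\
A(-x)=A(x),\qquad A(x+\bar n)=c\,H_nA(x)H_n^t .
\end{gathered}
\end{equation}
Here $\bar n$ is a half-period with characteristic $n$, and $c$ is a nonzero scalar depending on $x$ and $\bar n$. In particular $x\mapsto Q_x$ vanishes doubly at the odd half-periods. All of this holds for any ppav without vanishing theta-nulls.

A bundle $E\in M$ is sent to the function $f_E\in U$ with divisor $\{a\mid h^0(E\otimes\kappa a)>0\}$. One has (\cite{B}, \cite[\S1]{OP})
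\begin{equation}\label{duality}
\la f_E,f_F\ra=0\iff h^0(E\otimes F\otimes\kappa)>0 .
\end{equation}
Replacing $\kappa$ by $\kappa+\bar n$ twists this pairing by $H_n$. So by (\ref{Aprops}) the quartic $Q_x$ on $|2\Theta|$ depends, up to a scalar, only on the line bundle $\kappa x$, and we may change the symplectic basis freely.

Let $S$ be the polynomial ring on $U$, let $\LL$ be the theta bundle of $M$, and put $R=\bigoplus H^0(M,\LL^k)$ and $I=\ker(S\to R)$. Then $S_1=R_1$ and $S_2=R_2$ \cite{B}. The Verlinde formula gives
\begin{equation}\label{verlinde}
\dim R_3=Nr_g,\qquad \dim R_4=\frac{3^g+1}2+(N^2-1)\,\frac{3^{g-1}+1}2 .
\end{equation}
Decompose $S_4=\bigoplus_m S_4^m$, where $H_n$ acts on $S_4^m$ by $(-1)^{\la m,n\ra}$. The space $S_4^0$ of invariant quartics is spanned by the $q_m^2$ and has dimension $s_g=(N+1)(N+2)/6$. Note that $\dim S_4=s_g+(N^2-1)s_{g-1}$.

Differentiation is an isomorphism $S_4^0\otimes U\to S_3$ (see \cite[\S3]{OP}). As $U$ is irreducible, it identifies $\QQ\otimes U$ with $I_3$, where $\QQ\subset S_4^0$ consists of the invariant quartics singular along $M$. Writing $h_mQ=\la H_mf,\nabla Q\ra$, we obtain
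\begin{equation}\label{S1I3}
S_1I_3=\bigoplus_m h_m\QQ,\qquad h_m\QQ\subset S_4^m,\qquad h_0\QQ=\QQ .
\end{equation}

\section{Varying the curve}\label{hitchin}

Fix $w\in C$. Let $B$ be a small ball around $(C,w)$ in the Teichm\"uller space of pointed curves, on which no theta-null vanishes. Write $\cS_k,\cR_k,\cI_k$ for the sheaves on $B$ corresponding to $S_k,R_k,I_k$. The first two are vector bundles. We quote two results.

\begin{itemize}
\item[(a)] (Manon \cite{Ma}.) For a general curve, $R$ has generators in degrees $\le2$ and relations in degrees $\le4$. Since $S_2=R_2$, the map $S\to R$ is then onto and $I$ is generated in degrees $\le4$.
\item[(b)] (Hitchin \cite{H}; see \cite{BBMP}.) Let $t$ be a vector field on $B$. On the family of stable loci there are a vertical symmetric 2-tensor $G$ and differential operators $\Lambda_k$ on $\LL^k$ with local form
\[
\Lambda_k=(k+2)\,t+\sum G^{ij}\partial_i\partial_j+(\text{vertical terms of order}\le1).
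\]
\end{itemize}
We use (b) only for $k=1,2$.

\begin{prop}\label{transport}
\begin{enumerate}
\item The maps $\cS_k\to\cR_k$ are onto. In particular $\cI_k$ is a subbundle with fibres $I_k$, and $\dim\QQ=d_g$.
\item If the sheaves $\cS_1\cI_4$ and $\cS_2\cI_3$ are equal, then $\cI_k=\cS_{k-3}\cI_3$ for all $k\ge5$.
\end{enumerate}
\end{prop}

\begin{proof}
For local sections of $\LL$ put $\beta(a,b)=\Lambda_2(ab)-a\Lambda_1b-b\Lambda_1a$ and
\begin{equation}\label{Lambda}
\Lambda(a_1\cdots a_k)=\sum_i\Lambda_1(a_i)\prod_{l\ne i}a_l+\sum_{i<j}\beta(a_i,a_j)\prod_{l\ne i,j}a_l .
\end{equation}
Locally $\beta(a,b)=2G(da,db)+v(ab)+c\,ab$, where $v$ is a vector field lifting $t$ and $c$ is a function. By Leibniz's rule, the right side of (\ref{Lambda}) is an operator of the shape in (b) applied to the product $a_1\cdots a_k$. The formula is intrinsic, so these local operators glue and act on $\cR_k$.

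Since $\cS_1=\cR_1$ and $\cS_2=\cR_2$, formula (\ref{Lambda}) also defines $\Lambda$ on $\cS_k$. Indeed, multiplying any one factor by a function $\varphi$ on $B$ gives $\varphi\Lambda(a_1\cdots a_k)+(k+2)t(\varphi)a_1\cdots a_k$, whichever factor is chosen. As $t$ runs through the coordinate fields, the operators $\Lambda/(k+2)$ therefore give compatible connections on $\cS_k$ and $\cR_k$.

A coherent sheaf with a connection is locally free. The cokernel of $\cS_k\to\cR_k$ vanishes at a general point by (a), so it is zero. With (\ref{verlinde}) this proves part 1.

The operator $\Lambda$ preserves $\cI$. For $a,b\in\cS_1$ and $F\in\cS$, formula (\ref{Lambda}) gives
\[
\Lambda(abF)=a\Lambda(bF)+b\Lambda(aF)-ab\Lambda(F)+\beta(a,b)F .
\]
By induction $\Lambda(\cS_i\cI_3)\subset\cS_{i-1}\cI_4$ for $i\ge1$. Under the hypothesis of part 2, $\cS_{i-1}\cI_4=\cS_i\cI_3$ for $i\geq2$. Hence $\cI_k/\cS_{k-3}\cI_3$ has a connection for $k\geq5$. It too vanishes at a general point by (a), so it is zero.
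\end{proof}

\section{Canonical divisors of the form $2D+z+w$}\label{divisors}

Consider the \'etale cover of $C\times C$ of degree $N^2$ given by
\[
\Sigma=\{(z,w,x)\in C\times C\times J\mid 2x=z-w\}.
\]
Let $\Sigma_w\subset\Sigma$ be the connected curve on which $w$ is fixed. We usually name a point of $\Sigma$ by its coordinate $x$. A prime denotes differentiation in a local coordinate $z$.

Let $\Gamma\subset\Sigma$ be the closure of the set of zeros of $\theta(x)$ with $z\ne w$. Let $\Gamma_w$ be the set of such zeros on $\Sigma_w$.

\begin{lemm}\label{zeros}
Let $x\in\Gamma_w$.
\begin{enumerate}
\item $\kappa x=\oo(D+z)$ with $D\ge0$ and $2D+z+w$ canonical. Moreover $h^0(D)=h^0(D+z)$.
\item $\theta(x-2y)=0$ for all $y\in\Sigma_w$.
\item View $\omega=d\theta(x)$ as a 1-form on $C$. Then at $x$ we have $\theta'=0$ and $\theta''=\frac14\omega'(z)$.
\end{enumerate}
\end{lemm}

\begin{proof}
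The square of a section of $\kappa x$ is a section of $K(z-w)$. By the residue theorem it has no pole at $z$, so every section of $\kappa x$ vanishes at $z$. This gives part 1.

It follows that $\theta(x+u-z)=0$ for all $u\in C$. If $2y=u-w$ then $x-2y=-(x+u-z)$, which gives part 2. Differentiating in $u$ at $u=z$ gives $\omega(z)=0$ and $\partial_v^2\theta(x)=-\omega'(z)$, where $v$ is the derivative of the Abel map at $z$. Along $\Sigma_w$ we have $x'=v/2$. So $\theta'=0$ and $\theta''=\frac14\partial_v^2\theta+\frac12\omega'(z)=\frac14\omega'(z)$.
\end{proof}

By Riemann's singularity theorem, $\omega\neq0$ exactly when $h^0(D)=1$, and then $\omega$ has divisor $2D+z+w$. Conversely, each canonical divisor $2D+z+w$ with $z\neq w$ gives the point $D+z-\kappa$ of $\Gamma_w$.

The degree of $\Theta$ on $\Sigma_w$ is $N^2g/4$. Over $z=w$ the zeros of $\theta$ are the $N(N-1)/2$ odd half-periods, and all other zeros are multiple. Hence $|\Gamma_w|\le n_g$.

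Call $w$ \emph{simple} if $|\Gamma_w|=n_g$. This means that the zeros over $z=w$ are simple and the others exactly double. By the lemma, $w$ is simple if no canonical divisor $2D+z+w$ has $z=w$ or $z\in D$. A double zero cannot split under deformation. So simplicity is an open condition on $(C,w)$, and the points of $\Gamma_w$ then vary holomorphically.

A point $w$ is separating exactly when it is simple and $\theta_m(x)\ne0$ for all $x\in\Gamma_w$ and $m\ne0$.

\begin{prop}\label{general}
For a general pair $(C,w)$ of genus $g\geq 4$, the point $w$ is separating.
\end{prop}

\begin{proof}
Curves equipped with a canonical divisor having $s$ distinct points depend on $2g+s-2$ parameters. The stratum $\mathcal H$ with multiplicities $(2,\dots,2,1,1)$ is irreducible \cite{KZ}, of dimension $3g-2$. The other strata of divisors $2D+z+w$ have smaller dimension. So for general $(C,w)$ all these divisors lie in $\mathcal H$, and $w$ is simple.

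Suppose that the general $w$ is not separating. By dimension and irreducibility, a general member of $\mathcal H$ then shares its pair $(z,w)$ with a second divisor. So for general $C$ the curve $\Gamma$ is contained in the union of its translates by nonzero $\eta\in J[2]$.

Let $\Delta$ be the component of $\{z=w\}\subset\Sigma$ corresponding to an odd theta characteristic $\kappa'$. It lies in $\{\theta=0\}$, and $\Theta\cdot\Delta=0>\Delta^2$. So $\Gamma$ meets $\Delta$, over some point $(u,u)$. By lemma \ref{zeros} and semicontinuity, $\kappa'(-u)$ and $\kappa'\eta(-u)$ are both effective for some $\eta\neq0$. Thus the divisors of two distinct odd theta characteristics meet.

This does not happen on a general curve. On a hyperelliptic curve, two disjoint sets of $g-1$ Weierstrass points give odd theta characteristics with $h^0=1$ and disjoint divisors. This persists on nearby curves, and the monodromy group $\mathrm{Sp}(2g,\mathbf F_2)$ is doubly transitive on odd characteristics.
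\end{proof}

\begin{lemm}\label{lowgenus}
Let $C$ be nonhyperelliptic of genus $4$ or $5$. Then $z$ and $w$ are nonconstant on each component of $\Gamma$, and a general $w\in C$ is simple.
\end{lemm}

\begin{proof}
Consider a one-parameter family of forms $\omega$ with divisors $2D+z+w$, where $z\ne w$ and $(z,w)$ is nonconstant. Let $\dot\omega$ be the derivative at a general parameter. The form $\dot\omega^2/\omega$ has simple poles at the moving simple zeros of $\omega$, and no other poles. By the residue theorem, either both or neither of $z,w$ is a moving simple zero.

If neither is, $\dot\omega$ vanishes on $D+z+w$, so $h^0(D)=h^0(K-D-z-w)\ge2$. Then $g=5$ and $D$ belongs to the unique $g^1_3$. This makes $z+w$ constant, a contradiction. So $z$ and $w$ both move, and they are generically not in $D$.

Finally, odd theta characteristics have $h^0=1$ by Clifford's theorem, so a general $w$ lies in none of their divisors. The zeros of $\theta$ at the odd half-periods are then simple. There are no others over $z=w$, under our standing hypothesis on theta-nulls.
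\end{proof}

\section{Hecke transforms}\label{hecke}

Let $x\in\Sigma$ with $z\ne w$, and let $E\in M$. Nonzero covectors $\alpha\in E_z^*$ and $\beta\in E(w)_w^*$ define a subsheaf of colength 2 in $E(w)$. Let $F_{\alpha\beta}$ be its tensor product with $x$. This bundle has trivial determinant and contains $E(-z)\otimes x$.

Choose bases $\alpha_i$ and $\beta_j$, and write $F_{ij}$ for the four resulting bundles. The next lemma is a form of Fay's identity for the nonabelian Szeg\H o kernel \cite{F}, \cite{GP}.

\begin{lemm}\label{fay}
There are $u_{ij}\in U$, locally holomorphic in $x$, such that
\[
f_E(a+x)f_E(a-x)=u_{11}(a)u_{22}(a)-u_{12}(a)u_{21}(a).
\]
Here $u_{ij}$ is a nonzero multiple of $f_{F_{ij}}$ if $F_{ij}$ is semistable, and is zero otherwise. Thus at $f=f_E$ we have $A(x)=u_{11}u_{22}-u_{12}u_{21}$ in $\mathrm{Sym}^2U$.
\end{lemm}

\begin{proof}
Put $V=E\otimes\kappa xa$, and let $Z$ be a large effective divisor avoiding $z$ and $w$. As $a$ varies, the spaces $H^0(V(Z+w))$ form a vector bundle of rank $2\deg Z+2$ on $J$. Let $e_Z,e_z,e_w$ be the restriction maps to $Z,z,w$.

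Each of the following determinants is the theta function of the sheaf cut out by the corresponding vanishing conditions. The determinant $\det(e_Z,e_w)$ belongs to $V$, and gives $f_E(a+x)$. The determinant $\det(e_Z,e_z)$ belongs to $V(w-z)$, and gives $f_E(a-x)$. The determinant $u_{ij}=\det(e_Z,\alpha_ie_z,\beta_je_w)$ belongs to $F_{ij}\otimes\kappa a$. After rescaling, the required identity is the three-term Pl\"ucker relation among these minors.
\end{proof}

\begin{prop}\label{singular}
If $x\in\Gamma_w$ then $Q_x\in\QQ$ and $Q'_x\in I_4$.
\end{prop}

\begin{proof}
Since $\oo\subset E\otimes E$, the bundle $E\otimes F_{ij}\otimes\kappa$ contains $\kappa x(-z)$. This is effective by lemma \ref{zeros}, so $\la u_{ij},f_E\ra=0$ by (\ref{duality}). Hence $\nabla Q_x=4A(x)f$ vanishes at $f_E$. Moreover
\[
Q_x(f_E)=\la u_{11},f_E\ra\la u_{22},f_E\ra-\la u_{12},f_E\ra\la u_{21},f_E\ra
\]
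vanishes doubly at the points of $\Gamma_w$.
\end{proof}

This proves the first assertion of theorem \ref{explicit}. We write $\QQ_w\subset\QQ$ for the span of the $Q_x$ with $x\in\Gamma_w$.

\section{Theta functions of order three}\label{three}

In this section $(X,\Theta)$ is any ppav of dimension $p$ without vanishing theta-nulls, with the notation of section \ref{prelim}. Let $j:Y\to X$ be a map from a smooth projective curve, with $0\in j(Y)$. Put $Y'=\{(y,x)\mid 2x=j(y)\}$. We assume:
\begin{itemize}
\item[(i)] for general $b\in X$, the divisor of $\theta(j(y)+b)$ on $Y$ has $h^0=1$;
\item[(ii)] the set of $b$ for which $\theta(j(y)+b)$ vanishes identically has codimension at least 2.
\end{itemize}
The next lemma is an elementary Fourier--Mukai computation. Compare \cite{JP} and \cite{CLV} for related results on Abel--Jacobi and Abel--Prym curves.

\begin{lemm}\label{seesaw}
Restriction $H^0(X,3\Theta)\to H^0(Y',3\Theta)$ is bijective.
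\end{lemm}

\begin{proof}
By the theorem of the cube, $\theta(x)^3\theta(x+2b)$ and $\theta(2x+b)\theta(b)^3$ are sections of the same line bundle on $X\times X$. This bundle is a pull-back under $(x,b)\mapsto(2x,b)$. So for $s\in H^0(Y',3\Theta)$ we may take the trace of $s(x)\theta(x+2b)$ along $Y'\times X\to Y\times X$.

By (i), the trace has the form $\theta(j(y)+b)\,\hat s(b)$, where $\hat s$ is a rational section of $3\Theta$. By (ii), $\hat s$ is regular.

As $x$ runs through a coset of $X[2]$, the sections $b\mapsto\theta(x+2b)$ are eigenvectors for distinct characters of $X[2]$, hence independent. So $s\mapsto\hat s$ is injective, and $h^0(Y',3\Theta)\le3^p$.

The same construction applies with $X$ in place of $Y$, compatibly with restriction. If $s\in H^0(X,3\Theta)$ vanishes on $Y'$, then $\hat s=0$ and so $s=0$. Restriction is therefore injective, and so bijective.
\end{proof}

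\begin{cor}\label{bound}
The linear forms $\lambda$ on $S_4^0$ for which $\lambda(Q_x)/\theta(x)$ is regular on $Y'$ form a space of dimension at most $(3^p+1)/2$.
\end{cor}

\begin{proof}
The even function $\lambda(Q_x)\in H^0(4\Theta)$ determines $\lambda$, because the $\theta_m(2x)$ are independent and the $q_m^2$ span $S_4^0$. By the lemma there is $s\in H^0(X,3\Theta)$ such that
\[
\lambda(Q_x)-\theta(x)s(x)=\sum_m b_m\theta_m(2x)
\]
vanishes on $Y'$. As $Y'$ is stable under $X[2]$, each summand vanishes on $Y'$. Evaluating at $x=0$ gives $b_m=0$ for even $m$. Taking even parts, we find that $\lambda(Q_x)$ is $\theta$ times an even theta function of order 3. These functions form a space of dimension $(3^p+1)/2$.
\end{proof}

Conditions (i) and (ii) hold for $z\mapsto z-w\in J$ by Riemann's theorem, the set in (ii) being a translate of $W_{g-2}$. Suppose that $w$ is simple and that $\lambda$ kills $Q_x$ and $Q'_x$ for all $x\in\Gamma_w$. Since $Q_x$ also vanishes at the odd half-periods, $\lambda(Q_x)/\theta(x)$ is regular on $\Sigma_w$. This gives:

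\begin{cor}\label{invariantpart}
If $w$ is simple, the quartics $Q_x$ and $Q'_x$, for $x\in\Gamma_w$, span a subspace of codimension at most $(3^g+1)/2$ in $S_4^0$.
\end{cor}

\section{Restriction to Prym varieties}\label{prym}

Let $\eta\in J[2]$ be nonzero, with double cover $\pi:\ct\to C$ and covering involution $\sigma$. Write $\ker\mathrm{Nm}=P\cup P^-$ and $[\zt]=\zt-\sigma\zt\in P^-$. Choose the symplectic basis so that $\eta$ acts by a diagonal matrix $H_m$. Then $\kappa\eta$ is even, and $U$ is the orthogonal sum of the eigenspaces $U_+$ and $U_-$.

We recall the following from \cite{Mu}, \cite{vGP} and \cite[\S2]{OP}. The set $\Xi=\{y\in P\mid h^0(y\otimes\pi^*\kappa)>0\}$ is a symmetric theta divisor, not containing $0$. Let $\vartheta$ be its theta function. By the Schottky--Jung relations, $P$ has no vanishing theta-nulls. For a suitable square root $\zeta$ of $\eta$, the assignment $a\mapsto E_a=\zeta\otimes\pi_*a$ maps $P$ to $\bP U_+$ by the complete series $|2\Xi|$, and maps $P^-$ to $\bP U_-$.

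Write $k_P(a)=f_{E_a}$ for $a\in P$. By (\ref{duality}) and the projection formula, $\la k_P(a),k_P(b)\ra$ has the same divisor as $\vartheta(a+b)\vartheta(a-b)$. So $U_+$, with its bilinear form, plays the same role for $P$ as $U$ does for $J$. Let $A^P(y)$ and $Q^P_y$ be the corresponding matrices and quartics.

Fix $\wt\in\ct$ over $w$, and let $j(\zt)=[\wt]-[\zt]$.

\begin{lemm}
The curve $j:\ct\to P$ satisfies (i) and (ii) of section \ref{three}.
\end{lemm}

\begin{proof}
Identify $P$ with the variety of line bundles of norm $K$ and even $h^0$. The translates of $j$ are the maps $\zt\mapsto L(\sigma\zt-\zt)$, where $L$ has norm $K$ and odd $h^0$.

These $L$ form a variety of dimension $g-1$, and their effective divisors form a finite cover of $|K|$. So $h^0(L)=1$ outside codimension 2, and for general $L$ the divisor $Z\in|L|$ is reduced.

If $h^0(L)=1$, then by parity $L(\sigma\zt-\zt)$ is effective exactly when $\zt\in Z$. This proves (ii). Since $\deg j^*\Xi=2g-2=\deg Z$, the divisor in (i) is $Z$.
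\end{proof}

Let $\widetilde\Sigma=\{(\zt,y)\mid 2y=j(\zt)\}$. For $(z,x)\in\Sigma_w$ there is exactly one $\zt$ over $z$ such that
\begin{equation}\label{ydef}
y=\pi^*x\otimes\oo(\wt-\zt)\in P .
\end{equation}
This defines an \'etale double cover $\Sigma_w\to\widetilde\Sigma$, with fibres $\{x,x+\eta\}$.

\begin{lemm}\label{restriction}
\begin{enumerate}
\item For $z\ne w$ we have $Q_x|_{U_+}=\gamma(x)\,Q^P_y$, where $\gamma$ is locally a nonvanishing holomorphic function.
\item If $w$ is simple, the divisor of $\vartheta$ on $\widetilde\Sigma$ is the push-forward of $\Gamma_w$ plus the odd half-periods of $P$ over $\zt=\wt$.
\end{enumerate}
\end{lemm}

\begin{proof}
1. Apply lemma \ref{fay} to $E_a$, using the bases given by the two sheets of $\ct$ over $z$ and $w$. Then $F_{11}=E_{a+y}$ and $F_{22}=E_{a-y}$. The bundles $F_{12}$ and $F_{21}$ come from $P^-$, so $u_{12},u_{21}\in U_-$.

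At $f=k_P(a)$, the component of $A(x)$ in $\mathrm{Sym}^2U_+$ is therefore a nonzero multiple of $k_P(a+y)k_P(a-y)=A^P(y)$. The multiplier is a holomorphic function of $a\in P$, hence independent of $a$. Both matrices are quadratic in $f$, and no quadric contains $k_P(P)$. So the proportionality holds for all $f\in U_+$. Now contract twice with $f$.

2. If $x\in\Gamma_w$, then $y\otimes\pi^*\kappa=\oo(\pi^*D+\wt+\sigma\zt)$ is effective, so $\vartheta(y)=0$. Suppose first that $w$ is separating. Then the listed zeros are distinct, and their number is
\[
n_g+\frac{N^2}8-\frac N4=\frac{N^2(g-1)}8 .
\]
This is the degree of $\Xi$ on $\widetilde\Sigma$, so the list is complete. The case of a simple point follows by specialisation, using proposition \ref{general}.
\end{proof}

For the rest of this section and the next, we are in one of two cases.
\begin{itemize}
\item[(A)] $w$ is separating, and $\QQ_0=\QQ_w$.
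\item[(B)] $g=4$ or $5$, $w\in C$ is general, and $\QQ_0=\QQ$.
\end{itemize}
In both cases $w$ is simple.

\begin{prop}\label{quartics}
The space $I_4\cap S_4^0$ is spanned by $\QQ_0$ and the $Q'_x$, $x\in\Gamma_w$. It has codimension $(3^g+1)/2$ in $S_4^0$. For $m\ne0$ we have $I_4\cap S_4^m=h_m\QQ_0$.
\end{prop}

\begin{proof}
We claim that for each $\eta$, the space $\QQ_0|_{U_+}$ has codimension at most $(3^{g-1}+1)/2$ among the invariant quartics of $P$. Let $\lambda$ be a linear form on these quartics that kills $\QQ_0|_{U_+}$. By corollary \ref{bound}, it is enough to show that $\lambda(Q_y^P)/\vartheta(y)$ is regular on $\widetilde\Sigma$.

In case (A) this is immediate from lemma \ref{restriction}. In case (B) with $g=5$, we need in addition that $\Phi(x)=\lambda(Q_x|_{U_+})$ vanish doubly wherever $x$ and $x+\eta$ both lie in $\Gamma_w$. As $w$ is general, such points lie on common components of $\Gamma$ and $\Gamma+\eta$. Now $\Phi$ vanishes on $\Gamma$ by proposition \ref{singular}, and its divisor is $\eta$-invariant by (\ref{Aprops}). The double vanishing is then proposition \ref{genusfive} below. In case (B) with $g=4$, the claim only says that $\QQ|_{U_+}\ne0$, which is \cite[theorem 0.2(1)]{OP}.

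Since $h_mQ=4Q$ on $U_+$, the claim gives $\dim h_m\QQ_0\ge s_{g-1}-(3^{g-1}+1)/2$ for $m\neq0$. The subspaces in the statement lie in $I_4$ and belong to distinct characters. By corollary \ref{invariantpart} and (\ref{verlinde}), their sum has codimension at most $\dim R_4$ in $S_4$. Since $S_4\to R_4$ is onto, equality holds throughout.
\end{proof}

\section{A relation among quintics}\label{quintics}

Let $w$ be simple, and let $I_w\subset I_3$ be the span of the partial derivatives of $\QQ_w$. We lift points of $\Sigma_w$ to $C\times\bC^g$. For two such points $x,y$ define
\[
T(x,y)=\frac1N\sum_m\frac{\theta_m(x-2y)}{\theta_m(x)}\;H_m\otimes A(x)H_mf .
\]
This is an element of $U\otimes U\otimes U$ whose entries are cubics in $f$. Let $\tau$ exchange the last two factors.

\begin{lemm}\label{symmetry}
$\tau T(y,x)\equiv T(x,y)$ modulo $I_w$.
\end{lemm}

\begin{proof}
First take $f=k(a)$. Then $A(x)=\frac12\sum_\pm k(a\pm x)\otimes k(a\mp x)$, and (\ref{addition}) gives
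\[
T(x,y)=\frac12\sum_\pm k(a\pm(x-y))\otimes k(a\pm y)\otimes k(a\mp x).
\]
So the two sides agree for such $f$.

Now let $f$ be variable again. Fix a general $x$, and regard both sides as functions of $y$. The transformation rules for the $\theta_m$, together with (\ref{Aprops}), give
\begin{align*}
T(x,y+\bar n)&=c\,(H_n\otimes H_n\otimes1)\,T(x,y),\\
T(y+\bar n,x)&=\tilde c\,(H_n\otimes1\otimes H_n)\,T(y,x).
\end{align*}
In the second formula the term $m$ on the left corresponds to the term $m+n$ on the right. The scalars $c,\tilde c$ do not depend on $f$, so they are equal by the case $f=k(a)$. Thus $\tau T(y,x)$ and $T(x,y)$ transform in the same way under half-periods.

Next, $T(y,x)$ is holomorphic in $y$ modulo $I_w$. By the transformation rule it suffices to check two things.
\begin{itemize}
\item \emph{The term $m=0$ at $y\in\Gamma_w$.} The denominator $\theta(y)$ has a double zero. The factor $\theta(y-2x)$ vanishes by lemma \ref{zeros}, and $A(y)f$ vanishes modulo $I_w$.
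\item \emph{The terms with $m$ odd at $y=0$.} Here $\theta_m(y)$ has a simple zero, while $A(y)H_mf$ vanishes doubly by (\ref{Aprops}). So these terms tend to $0$.
\end{itemize}
The even terms at $y=0$ add up to $A(x)\otimes f$. By (\ref{addition}) it follows that $\tau T(0,x)=T(x,0)$.

Finally, expand $\tau T(y,x)-T(x,y)$ in the basis $H_m$ of the first two factors, and divide the $m$th coefficient by $\theta_m(x-2y)$. Modulo $I_w$, the quotient descends to a vector-valued meromorphic function of $u\in C$, where $2y=u-w$. Its poles are bounded by the divisor of $\theta_m(x+w-u)$. By Riemann's theorem this divisor has degree $g$ and is nonspecial, so the function is constant. It vanishes at $u=w$, so it is zero.
\end{proof}

We have $\theta_m(-x)H_m=\theta_m(x)H_m^t$. So (\ref{addition}) gives $T(x,x)=f\otimes A(x)$. By the lemma, the derivative of $T(x,x)$ is congruent to $(1+\tau)\,\partial_yT(x,y)|_{y=x}$. That is,
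\begin{equation}\label{ode}
f\otimes A'(x)\equiv(1+\tau)\,\frac2N\sum_m\frac{\theta_m'(x)}{\theta_m(x)}\;H_m^t\otimes A(x)H_mf \pmod{I_w}.
\end{equation}
(This was suggested by the Knizhnik--Zamolodchikov equation of conformal field theory.)

\begin{prop}\label{key}
In both cases (A) and (B), we have $\cS_1\cI_4=\cS_2\cI_3$ on a sufficiently small ball $B$. In case (A) we also have $S_1I_4=S_2I_w$.
\end{prop}

\begin{proof}
Shrink $B$ so that the marked point stays simple. By proposition \ref{quartics} and Nakayama's lemma, we may assume that $\cI_4$ is generated by $\cS_1\cI_3$ and the $Q'_x$, $x\in\Gamma_w$. We may also assume that its noninvariant part lies in $\cS_1\cI_3$. It remains to show that $\cS_1Q'_x\subset\cS_2\cI_3$.

Work on the total space of the curves $\Sigma_w$, near a point of $\Gamma_w$. There all zeros of the $\theta_m$ are exactly double, so $\theta_m=\rho_m^2$ with $\rho_m$ holomorphic. By (\ref{Aprops}), $A(x)H_mf$ is a multiple of $H_m\nabla Q_{x+\bar m}$. The quartic $Q_{x+\bar m}$ lies in the subbundle $\QQ$ along $\rho_m=0$. Hence
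\[
A(x)H_mf\equiv\rho_mv_m\pmod{\cI_3},\qquad v_m=H_m\nabla \widetilde Q_m,
\]
for some holomorphic family $\widetilde Q_m$ of invariant quartics. Note that $\la v_m,f\ra=\pm h_m\widetilde Q_m\in S_4^m$.

Substitute this in (\ref{ode}). Both sides become holomorphic. As $\cI_3$ is a subbundle, the congruence holds for sections and not only pointwise. Contracting the last two factors with $f$ gives
\begin{equation}\label{quintic}
Q'_x\,f\equiv\frac8N\sum_m\rho_m'\la v_m,f\ra\,H_m^tf\pmod{\cS_2\cI_3}.
\end{equation}

Now restrict to $x\in\Gamma_w$, that is, to $\rho_0=0$. For $m\ne0$,
\[
\rho_m\la v_m,f\ra\equiv\la H_mf,A(x)f\ra\equiv0\pmod{\cS_1\cI_3}.
\]
By proposition \ref{general}, $\rho_m(x)\ne0$ at a general point of $B$. So $\la v_m,f\ra$ is a section of the subbundle $\cI_4$. It has a nontrivial character, and therefore lies in $\cS_1\cI_3$.

For $m=0$, differentiating $Q_x\equiv\rho_0\la v_0,f\ra$ gives $Q_x'\equiv\rho_0'\la v_0,f\ra$. So (\ref{quintic}) reduces to
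\[
\Bigl(1-\frac8N\Bigr)Q'_x\,f\equiv0\pmod{\cS_2\cI_3}.
\]
The entries of $f$ span $\cS_1$, and $N\neq8$. This proves the first assertion.

In case (A), repeat the computation on the single curve $C$, with $I_w$ in place of $\cI_3$. For $m\ne0$ we now have $\rho_m(x)\ne0$, so $\la v_m,f\ra\in S_1I_w$ directly. Hence $S_1Q_x'\subset S_2I_w$. By proposition \ref{quartics}, $I_4$ is spanned by $S_1I_w$ and the $Q'_x$.
\end{proof}

\begin{proof}[Proof of theorems \ref{main} and \ref{explicit}]
By propositions \ref{transport} and \ref{key}, we have $R=S/I$, $\dim\QQ=d_g$, and $I_k=S_{k-3}I_3$ for $k\ge5$. So $M=\mathrm{Proj}\,R$ is the scheme defined by $I_3$, which is the span of the partial derivatives of $\QQ$.

We have $I_2=0$ and $\dim I_3=Nd_g$. By (\ref{S1I3}) and proposition \ref{quartics},
\[
I_4/S_1I_3=(I_4\cap S_4^0)/\QQ .
\]
This has dimension $s_g-(3^g+1)/2-d_g=e_g$, which proves theorem \ref{main}.

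If $w$ is separating, then $I_k=S_{k-4}I_4=S_{k-3}I_w$ for $k\ge5$, by proposition \ref{key}. With proposition \ref{singular} this proves theorem \ref{explicit}.
\end{proof}

\begin{rems}\label{sharp}
(i) For $g\geq4$ we have $r_g>(3.6)^{g-1}>(3^g+1)/2$, so $e_g>0$. Thus the cubics generate the ideal sheaf but not the homogeneous ideal, and the exception in degree 4 is necessary.

(ii) Suppose that $M$ is the singular scheme of a single quartic. On the stable locus its Hessian is then an isomorphism $\mathcal N\to\mathcal N^*\otimes\LL^4$, where $\mathcal N$ is the normal bundle. This bundle has rank $N-3g+2$, and its determinant is $\LL^{N-4}$ because $K_M=\LL^{-4}$. Taking determinants gives $2^g=6g-8$, which fails for $g\ge5$.
\end{rems}

\section{Curves of genus five}\label{five}

It remains to prove the statement used in proposition \ref{quartics}. Let $C$ have genus 5 and no vanishing theta-nulls, and keep the notation of section \ref{prym}.

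The curve $C$ is not hyperelliptic. It is not bielliptic either: otherwise $K$ would be pulled back from a line bundle of degree 4 on an elliptic curve, and a square root of this bundle would give a vanishing theta-null.

\begin{prop}\label{genusfive}
Let $\Phi\in H^0(J,4\Theta)$ vanish doubly at the odd half-periods, and vanish on $\Gamma$ and on $\Gamma+\eta$. Then $\Phi|_\Sigma$ vanishes doubly along every common component of $\Gamma$ and $\Gamma+\eta$.
\end{prop}

Let $Y$ be the normalisation of a common component. At its general point we have two canonical divisors $2D+z+w$ and $2D^\eta+z+w$, with $D-D^\eta\sim\eta$.

Let $\nu_1,\nu_2$ be the degrees of $z,w:Y\to C$. They are positive by lemma \ref{lowgenus}. Put $\nu=\nu_1+\nu_2$, and let $\delta$ be the degree on $Y$ of the diagonal of $C\times C$. The difference map pulls $\Theta$ back to $4(F_1+F_2)$ plus the diagonal, where the $F_i$ are the fibre classes. So the degree of $\Theta$ on $Y$ is
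\[
\ell=\nu+\delta/4 .
\]

\begin{lemm}\label{disjoint}
At a general point of $Y$, the divisors $D$ and $D^\eta$ are disjoint.
\end{lemm}

\begin{proof}
Suppose not. Since $2D\sim2D^\eta$ and $C$ has no $g^1_2$, we have $D=u+D_1$ and $D^\eta=u+D_1^\eta$, with $D_1$ and $D_1^\eta$ disjoint of degree 2.

If $D_1$ is constant along $Y$, then $2u+z+w$ moves in the pencil $|K-2D_1|$. By Bertini's theorem $u$ is fixed. So $z+w$ moves in a $g^1_2$, which is impossible.

Otherwise $D_1$ traces a curve $Y_1\subset W_2$. For general $D_1,D_2\in Y_1$, the divisors $D_1+D_2^\eta$ and $D_1^\eta+D_2$ are distinct and linearly equivalent. So $Y_1+Y_1+\eta\subset W^1_4$, which has dimension at most 1 by Martens' theorem. Hence $Y_1$ is a translate of an elliptic curve. But a curve whose symmetric square contains an elliptic curve is hyperelliptic or bielliptic \cite{HS}.
\end{proof}

\begin{lemm}\label{strict}
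$\delta<4\nu$.
\end{lemm}

\begin{proof}
Let $\widetilde Y\to Y$ be the \'etale double cover given by the choice of $\zt$. Condition (\ref{ydef}) determines $\wt$, so $\widetilde Y$ maps to $\ct\times\ct$.

At a point with $z=w$, both $\kappa x$ and $\kappa x\eta$ are odd. So $h^0(\pi^*(\kappa x))$ is even, $\pi^*x\in P$, and $\zt=\wt$. Thus $\widetilde Y$ misses the graph $\Delta_\sigma$ of $\sigma$, and has degree $2\delta$ against the diagonal $\Delta_1$.

The map $(\zt,\wt)\mapsto[\zt]+[\wt]$ pulls $\Xi$ back to the class $8(F_1+F_2)-\Delta_1+\Delta_\sigma$. Hence $8\nu-2\delta\ge0$.

Suppose that equality holds. Then $[\zt]+[\wt]$ is constant on each component of $\widetilde Y$. The Abel--Prym map is an embedding, so such a component maps onto the graph of an involution of $\ct$. By the class formula this involution has 16 fixed points. As $\ct$ has genus 9, it is bielliptic. It is unique by the Castelnuovo--Severi inequality, so it commutes with $\sigma$. It therefore descends to an involution of $C$ with at least 8 fixed points. This makes $C$ hyperelliptic or bielliptic, a contradiction.
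\end{proof}

\begin{proof}[Proof of proposition \ref{genusfive}]
Exchanging the roles of $z$ and $w$ if necessary, assume $\nu_1\ge\nu_2$.

On the surface $Y\times C$, let $F$ be a fibre over $Y$, and let $Z_1,Z_2$ be the graphs of $z,w$. The form $\omega=d\theta(x)$ has divisor $2\cD+Z_1+Z_2$, of class $K_C+\ell F$. Here $\cD$ is effective, and we allow half-integral multiples of fibres in it. In the same way $d\theta(x+\eta)$ gives a divisor $\cD^\eta$, numerically equivalent to $\cD$. From $Z_i^2=-8\nu_i$ and $Z_1\cdot Z_2=\delta$ we find
\begin{equation}\label{numbers}
2\,\cD\cdot Z_1=\ell+16\nu_1-\delta,\qquad \cD\cdot\cD^\eta=2\delta-3\ell .
\end{equation}

Let $\mu$ be the degree of the divisor $\min(\cD|_{Z_1},\cD^\eta|_{Z_1})$. By lemma \ref{disjoint}, the horizontal parts of $\cD$ and $\cD^\eta$ meet properly. Their contribution to $\mu$ is thus at most their intersection number. A fibre occurring with multiplicities $a$ and $a^\eta$ adds at most $a+a^\eta$ to $\mu$, and adds $3(a+a^\eta)$ to $\cD\cdot\cD^\eta$. Hence $\mu\le 2\delta-3\ell$. Lemma \ref{strict} says that $\delta<2\ell$, so
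\begin{equation}\label{mu}
\mu<\ell .
\end{equation}

By lemma \ref{lowgenus}, locally on $\Sigma$ we can write $\theta=\epsilon\rho^2$. Here $\rho$ is an equation of $\Gamma$, and $\epsilon$ is an equation of the odd components of $\{z=w\}$. On $Y$, lemma \ref{zeros} gives $2\epsilon(\partial_z\rho)^2=\frac14\omega'(z)$. The right side has divisor $(2\cD+Z_2)|_{Z_1}$, and $\epsilon$ has divisor $Z_2|_{Z_1}$. So $\partial_z\rho$ has divisor $\cD|_{Z_1}$ on $Y\cong Z_1$. Likewise, if $\rho^\eta$ is an equation of $\Gamma+\eta$, then $\partial_z\rho^\eta$ has divisor $\cD^\eta|_{Z_1}$.

By hypothesis $\Psi=\Phi/\epsilon^2$ is holomorphic, and is divisible by $\rho$ and by $\rho^\eta$. So $\partial_z\Psi|_Y$ is a section of a line bundle of degree $4\ell-2\delta+8\nu_1$, vanishing on both $\cD|_{Z_1}$ and $\cD^\eta|_{Z_1}$. If it were nonzero, (\ref{numbers}) would give
\[
\mu\ \ge\ (\ell+16\nu_1-\delta)-(4\ell-2\delta+8\nu_1)\ \ge\ 4\nu+\delta-3\ell\ =\ \ell ,
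\]
contrary to (\ref{mu}). So $\partial_z\Psi$ vanishes on $Y$. Since $w$ is nonconstant on $Y$, the field $\partial_z$ is generically transverse to the component, and $\Phi$ vanishes doubly along it.
\end{proof}

\end{document}
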